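\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\swapnumbers
\newtheorem{Prop}{Proposition}[subsection]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{Thm*}{Theorem}
\newtheorem*{maintheorem}{Main theorem}
\theoremstyle{remark}
\newtheorem{Question}{Question}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathrm B}
\newcommand{\T}{\mathcal T}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\cc}{\mathbf c}
\newcommand{\CC}{\mathbf C}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}

\title{Tautological classes of aspherical manifolds with an abelian normal subgroup}
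\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed, oriented, smooth, aspherical manifold. We show that if $\pi_1(M)$ has a non-trivial elementary amenable normal subgroup, then all rational tautological classes of all oriented smooth $M$-bundles vanish. For arbitrary $M$ these classes are pulled back from the outer automorphism group of $\pi_1(M)$. Neither statement has a conjectural hypothesis. Along the way we show that abelian normal subgroups of $\pi_1(M)$ are finitely generated.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p\colon E\to B$ be an oriented smooth bundle whose fibre is a closed $d$-manifold $M$. Evaluating $c\in H^k(\B\mathrm{SO}(d);\Q)$ on the vertical tangent bundle and integrating over the fibre gives the \emph{tautological class}
\[\kappa_c(p)=p_!\,c(T_v(p))\in H^{k-d}(B;\Q).\]
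We write $\kappa_c(M)$ for the class of the universal bundle over $\B\Diff^+(M)$. Surfaces of large genus, and their products, are aspherical manifolds for which many of these classes are non-zero. On the other hand, the Euler characteristic of an aspherical manifold vanishes if its fundamental group has non-trivial centre \cite{Go1}, or merely a non-trivial abelian normal subgroup \cite{Ro}. This paper extends that vanishing to all tautological classes.

Bustamante, Farrell and Jiang \cite{BFJ} obtained vanishing theorems for non-positively curved fibres, including one for arbitrary torus bundles. Hebestreit, Land, L\"uck and Randal-Williams \cite{HLLRW} treated aspherical $M$ satisfying the block Borel conjecture and the central part of Burghelea's conjecture. They showed that $\kappa_c(p)=0$ for $k\neq d$, provided the structure group is the group $\Diff_h(M)$ of diffeomorphisms homotopic to the identity. We prove the following.

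\begin{maintheorem}
Let $M$ be a closed, connected, oriented, smooth, aspherical $d$-manifold with fundamental group $\Gamma$.
\begin{enumerate}[(i)]
\item If $\Gamma$ has a non-trivial elementary amenable normal subgroup, then
\[0=\kappa_c(M)\in H^*(\B\Diff^+(M);\Q)\]
for all $c\in H^*(\B\mathrm{SO}(d);\Q)$.
\item In any case, every $\kappa_c(M)$ is pulled back from $H^*(\B\Out^+(\Gamma);\Q)$. In particular those of positive degree vanish on $\B\Diff_h(M)$.
\end{enumerate}
\end{maintheorem}

Part (ii) contains the main theorem of \cite{HLLRW} with both conjectural hypotheses removed. Part (i) goes further in two ways: the monodromy is unrestricted, and the normal subgroup need not be central, even virtually. The central case answers the smooth version of one half of \cite[Question 5]{HLLRW}; for block bundles a negative answer was expected there. Rational coefficients cannot be replaced by arbitrary ones, since Bustamante \cite{Bu} has found aspherical manifolds with non-trivial centre and non-zero mod $2$ tautological classes.

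\subsection{Abelian normal subgroups}

We deduce part (i) from a theorem about a single manifold, applied to the total spaces of bundles over aspherical bases. It says that, as far as Pontryagin classes can tell, an abelian normal subgroup behaves like the fibre of a Seifert fibration.

\begin{Thm*}
Let $W$ be a closed, oriented, smooth, aspherical $w$-manifold, and $A$ an abelian normal subgroup of $\pi=\pi_1(W)$ of rank $r$. Then $A\cong\Z^r$, the groups $H^j(\pi/A;\Q)$ vanish for $j>w-r$, and the rational Pontryagin classes of $W$ are pulled back from $\pi/A$.
\end{Thm*}

For the centre, the first two assertions answer Questions 1 and 2 of \cite{HLLRW} for oriented smooth manifolds. A central subgroup gives a homotopy action of a torus on $W$, which is what \cite{HLLRW} exploits. In general there is no such action. Instead we pass to a torus bundle over $W$, and use unipotent automorphisms of its fundamental group to place $A$ in the centre of a Heisenberg group.

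\subsection{Signatures}

This argument needs the Novikov conjecture for auxiliary groups about which nothing is known, and finite generation needs a local version of it. We therefore prove the homotopy invariance of higher signatures for all groups (Theorem \ref{novikov}). There are two ingredients. First, the space of paths of length $O(n)$ in a Cayley graph has an equivariant random cover of which an orbit segment of the time shift, of length comparable to $n$, meets only $o(n)$ members. Second, a controlled hermitian form has a well-defined homological signature as soon as its control is better than a \emph{linear} function of this multiplicity. It is essential that the forms have inverses of finite propagation, and we claim nothing about analytic assembly maps.

The first ingredient is modelled on the sparse chain theorem in OpenAI's proof of the Bass conjecture \cite{OAI}, which builds on work of Papasoglu, Alpert and Braun--Sauer. From there we take the idea of playing the exponential number of paths against a superexponential gain, over an auxiliary probability space. Our proof is different, and uses random centres as in \cite{MPX}. The transfer to the space of paths follows the method of Farrell and Jones, in the $L$-theoretic form due to Bartels and L\"uck \cite{BL}. Indefinite coefficient systems go back to Lusztig \cite{Lu}, and our twisted form resembles the spectral localiser of Loring and Schulz-Baldes. Detecting homology by families of maps to Euclidean space is due to Connes, Gromov and Moscovici \cite{CGM}, and was recently used for higher $\widehat A$-genera in \cite{MWXYZ}. Finally, comparing signatures across the characters of a profinite group is, to our recollection, an idea from OpenAI's work on the Hilbert--Smith conjecture.

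\subsection*{Organisation of the paper}
Section \ref{sec:trails} constructs the covers and Section \ref{sec:sign} the signatures. Section \ref{sec:normal} applies both to abelian normal subgroups. The main theorem is proved in Section \ref{sec:vanishing}, which uses only Corollary \ref{bound}, Proposition \ref{cd} and Theorem \ref{fg} from the earlier sections. Section \ref{sec:questions} gives examples and records what remains open.

\section{Covers of spaces of trails}\label{sec:trails}

In this section $G$ is a group with a finite symmetric generating set $S\ni1$ of cardinality $D$, and $d_S$ is the left invariant word metric.

\subsection{Trails}

Fix an integer $n$. Elements $x_0,\dots,x_{6n}\in G$ with $d_S(x_{i-1},x_i)\le1$, and times $0=\tau_0\le\tau_1\le\dots\le\tau_{6n+1}=6n$, determine a step function $\gamma\colon[0,6n]\to G$ with value $x_i$ on $(\tau_i,\tau_{i+1})$. We call such functions \emph{trails}, and give the set $\T$ of trails the metric $\int d_S(\gamma,\gamma')$. It is the realisation of the simplicial subset of $E_\bullet G$ generated by the simplices $(x_0,\dots,x_{6n})$, and $G$ acts on it cocompactly. Two trails are \emph{$\eta$-neighbours} if, possibly after interchanging them,
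\[\int_2^{6n-2}d_S(\gamma(t),\gamma'(t+\rho))\,dt\le\eta\qquad\text{for some }|\rho|\le2.\]

\begin{Prop}\label{cover}
Let $\delta>0$. For all large $n$ there are a compact metrisable $G$-space $\Omega$ with an invariant probability measure, constants $R,\eta>0$, and a continuous equivariant map $f\colon\Omega\times\T\to[0,1]^G$, uniformly Lipschitz in the trail, with the following properties.
\begin{enumerate}[(i)]
\item We have $\max_zf_z(\omega,\gamma)=1$, and $f(\omega,\gamma)$ is supported within distance $R$ of the values of $\gamma$.
\item If $\gamma_0,\dots,\gamma_m$ are successive $\eta$-neighbours and $m\le n/20$, then the vectors $f(\omega,\gamma_i)$ are pairwise $\frac16$-close in the supremum norm, and the union of their supports has at most $\delta n$ elements.
\end{enumerate}
\end{Prop}

\subsection{Random centres}

Choose a smooth probability density $\psi$ supported in $[0,1]$ with $\psi\ge1$ on $[\frac14,\frac34]$, and let $c$ bound $|\psi|$ and $|\psi'|$. The constants $C_1,C_2,\dots$ below depend only on $D$ and $\psi$. For a trail $\gamma$, $z\in G$, $s\in[0,5n]$ and $r\in[0,4n]$ put
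\begin{align*}
h_z(s)&=\frac1n\int\psi\Big(\frac{t-s}n\Big)d_S(z,\gamma(t))\,dt,& p_z(s)&=\frac{(2D)^{-h_z(s)}}{\sum_{y\in G}(2D)^{-h_y(s)}},\\
\mu_z(r)&=\frac1n\int\psi\Big(\frac{s-r}n\Big)p_z(s)\,ds,& m_z&=\frac1n\int_0^{5n}p_z(s)\,ds.
\end{align*}
Then $\sum_zm_z=5$, $\mu_z\le cm_z$ and $|\mu_z'|\le cm_z/n$. With $\Psi(u)=\int_u^\infty\psi$ we have
\begin{equation}\label{eq:h}
h_z(s)=d_S(z,x_0)+\sum_{i=1}^{6n}\big(d_S(z,x_i)-d_S(z,x_{i-1})\big)\Psi\Big(\frac{\tau_i-s}n\Big).
\end{equation}
Thus $|h_z(s)-d_S(z,x_0)|\le6n$, and so
\begin{equation}\label{eq:decay}
p_z(s)\le(2D)^{12n-d_S(z,x_0)}.
\end{equation}
Hence the ball of radius $C_1n$ about $x_0$ carries at least half the mass of each $p(s)$. Put $\lambda=D^{-C_1n}$. Given $\omega\in[\lambda,1+\lambda]^G$, let
\[y(r)=\min_z\ \omega_z/\mu_z(r).\]
Call $z$ a \emph{centre} of $\gamma$ if it attains this minimum for some $r\in[0,4n]$.

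\begin{Lemma}\label{centres}
For large $n$ there is a closed invariant subset $\Omega\subset[\lambda,1+\lambda]^G$, carrying an invariant probability measure, such that for $\omega\in\Omega$ every trail has at most $\delta n$ centres.
\end{Lemma}

\begin{proof}
\emph{Rounding.} A \emph{rounded trail} is obtained by replacing each $\tau_i$ by $\lfloor\tau_i\rfloor$ or $\lfloor\tau_i\rfloor+1$. The new times need not be monotone, but \eqref{eq:h} still defines quantities $\bar h_z,\bar p_z,\bar\mu_z,\bar m_z$ satisfying the estimates above. There are at most $(8D)^{6n}$ rounded trails with a given $x_0$.

Round the times independently and without bias. Each summand of \eqref{eq:h} changes by at most $c/n$, and its expectation changes by at most $c/n^2$. Hence $|\bar h_z-h_z|\le6c$ and $\mathbb E|\bar h_z-h_z|=O(n^{-1/2})$, uniformly in $z$ and $s$. Since $\bar p_z/p_z=(2D)^{h_z-\bar h_z}/\sum_yp_y(2D)^{h_y-\bar h_y}$, we obtain
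\begin{equation}\label{eq:round}
\bar p_z\le C_2p_z,\qquad\mathbb E|\bar p_z-p_z|\le C_2n^{-1/2}p_z.
\end{equation}

\emph{Bad events.} Let the $\omega_z$ be independent and uniformly distributed. We shall choose a constant $K$ and an integer $q\ge2$, independent of $n$. Put $Y=KC_2n$ and $r_j=4nj/q$. For each rounded trail consider the following open events.
\begin{enumerate}[(I)]
\item For an interval $U\subset[0,5n]$ with integer endpoints and length at least $n/3$: every $z$ within distance $C_1n$ of $x_0$ has $\omega_z>K\int_U\bar p_z$.
\item For a choice of $y_1,\dots,y_q\in\{0,Y/q,2Y/q,\dots,Y\}$: at least $\delta n/2$ elements $z$ satisfy
\[\big|\omega_z-\max_jy_j\bar\mu_z(r_j)\big|<13cY\bar m_z/q.\]
\end{enumerate}
As $\mathbb P(\omega_z>u)\le e^{\lambda-u}$, an event of type (I) has probability at most $e^{1-Kn/6}$. In (II) the probabilities of the individual inequalities sum to at most $130cY/q$. So an event of type (II) has probability at most
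\[\big(260ecKC_2/(\delta q)\big)^{\delta n/2}.\]

The inequality in (II) forces $\lambda\le14cY\bar m_z$. By \eqref{eq:decay}, once $n$ is large in terms of $K$, each event therefore only involves variables within distance $C_3n$ of $x_0$. For $n$ large in terms of $K$ and $q$, it shares variables with at most
\[D^{2C_3n}(8D)^{6n}\big((5n+1)^2+(q+1)^q\big)\le e^{C_4n}\]
events. Choose first $K$ and then $q$ so that all the probabilities are at most $e^{-(C_4+1)n}$. The hypothesis of the Lov\'asz local lemma then holds for large $n$.

Let $\Omega$ be the set of $\omega$ avoiding all these events. Run the resampling algorithm of Moser and Tardos \cite{MT}, with an independent Poisson clock for each event. Their witness tree estimate does not use finiteness of the family of events, and shows that almost surely each event is resampled only finitely often. The limit lies in $\Omega$ and its law is invariant. See \cite{Be} for this form of the local lemma in general.

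\emph{Counting centres.} Let $\omega\in\Omega$ and let $\gamma$ be a trail. Avoiding (I) for $U\subset[r+\frac n4,r+\frac{3n}4]$ gives $y(r)\le Y$, by \eqref{eq:round}. A centre $z$ satisfies $\omega_z=\max_ry(r)\mu_z(r)$. Let $y_j$ be the maximum of $y$ on $[r_{j-1},r_j]$, rounded to a multiple of $Y/q$. Then
\[\big|\omega_z-\max_jy_j\mu_z(r_j)\big|\le5cYm_z/q\]
for every centre. By \eqref{eq:round} and Markov's inequality, for large $n$ any given $z$ satisfies $\frac1n\int|\bar p_z-p_z|\le m_z/q$ with probability at least $\frac12$. If there were more than $\delta n$ centres, one rounding would achieve this for at least $\delta n/2$ of them. For these $|\bar\mu_z-\mu_z|\le cm_z/q$ and $m_z\le2\bar m_z$, so an event of type (II) would occur.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cover}]
Put $u_z(r)=\log(\omega_z/\mu_z(r))-\log y(r)\ge0$. By \eqref{eq:decay} we have $u_z\ge1$ outside some distance $R$ from the trail. By Lemma \ref{centres} and cocompactness of $\Omega\times\T$, there is a $\theta\in(0,1)$ such that $\min_ru_z(r)<\theta$ always holds for at most $\delta n$ elements $z$. Define
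\[f_z(\omega,\gamma)=\max_r\Big(1-\frac{|r-2n|}n-\frac{2u_z(r)}\theta\Big)_+.\]
This satisfies (i), and only $r\in[n,3n]$ contribute.

The number $u_z(r)$ depends only on $\gamma|_{[r,r+2n]}$, in a way that is invariant under translation of time and uniformly Lipschitz. Any two trails in a chain as in (ii) agree on $[\frac n2,\frac{11n}2]$ up to a shift of at most $n/10$ and an error of at most $n\eta$. For small $\eta$ their values under $f$ therefore differ by at most $\frac16$. Moreover, if $f_z(\omega,\gamma_i)>0$ then $\min_ru_z(r)<\theta$ for the trail $\gamma_0$. This proves (ii).
\end{proof}

\section{Signatures of controlled forms}\label{sec:sign}

Matrices in this section have complex entries, with finitely many non-zero ones in each row and column. If the index set maps to a metric space, the \emph{propagation} of a matrix is the supremum of the distances between indices joined by a non-zero entry. A \emph{form} is an invertible hermitian matrix. Bounds on the propagation of a form, and continuity in families, always refer to both the matrix and its inverse. The \emph{signature} of an invertible self-adjoint matrix over a $C^*$-algebra is the difference of its positive and negative spectral projections in $K_0$.

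\subsection{From complexes to forms}\label{sec:fold}

The complexes below have unbounded length, so we need an explicit way of turning them into forms. Let $(E,\partial)$ be a based $\Z/2$-graded complex, and $\phi$ an even hermitian matrix with $\phi\partial+\partial^*\phi=0$. On $E\oplus E$ put
\[\D=\begin{pmatrix}\partial&0\\\phi&\partial^*\end{pmatrix},\qquad\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}.\]
Then $\D^2=0$ and $\sigma\D$ is hermitian. Both $\D$ and $\sigma$ are odd for the grading with even part $E_{\mathrm{ev}}\oplus E_{\mathrm{odd}}$. Call $\phi$ a \emph{duality} if $\D$ has an odd contraction $H$. Replacing $H$ first by $\frac12(H+\sigma H^*\sigma)$ and then by $H\D H$, we arrange that $\sigma H$ is hermitian and $H^2=0$. Thus $(\D+H)^2=1$, and
\[q(\phi)=\sigma(\D+H)|_{E_{\mathrm{ev}}\oplus E_{\mathrm{odd}}}\]
is a form. Its propagation is at most three times that of the original data.

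The construction is additive and continuous. Contractions form a convex set, so up to homotopy the choice of $H$ does not matter. Conjugation by $\mathrm{diag}(1,-1)$ shows that $q(-\phi)$ is homotopic to $-q(\phi)$. If $E$ is purely even then $q(\phi)=\phi$.

Now let $W$ be a closed, oriented, smooth manifold of even dimension, and $\widetilde W$ a regular $G$-cover. Take the $k$-fold edgewise subdivision of a smooth triangulation of $W$. Symmetrised Poincar\'e duality gives a $G$-invariant duality $\phi_k$ on the cochains of $\widetilde W$, the operator called $S$ in \cite{HR1,HR2}. Put $a_k=q(\phi_k)$.

\begin{Lemma}\label{fine}
The contractions can be chosen so that the following hold.
\begin{enumerate}[(i)]
\item The form $a_k$ has propagation $O(1/k)$ in $\widetilde W$. The entries of $a_k^{\pm1}$, and the number of non-zero ones in a row, are bounded independently of $k$.
\item The form $a_k\oplus-a_1$ is equivariantly homotopic to its negative, with propagation bounded independently of $k$. If $W=W_0\sqcup-W_1$, where $W_0$ and $W_1$ are oriented homotopy equivalent over $\B G$, the same is true of $a_k$.
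\item In the $K$-theory of the equivariant Roe algebra of the union $\bigsqcup_kk\widetilde W$ of rescaled covers, the signature of $(a_k)_k$ is the index of the signature operator.
\end{enumerate}
\end{Lemma}

\begin{proof}
The triangulation of $\bigsqcup_kk\widetilde W$ has bounded geometry. For such triangulations Poincar\'e duality is a geometrically controlled chain equivalence \cite{HR2}, which gives (i).

Higson and Roe also show in \cite{HR2} that the signature of $\partial+\partial^*+\phi$ is the index of the signature operator. Deform $H$ to $\D^*\Delta^{-1}$, where $\Delta=\D\D^*+\D^*\D$, and then deform $\Delta^{-1}$ to $1$. This joins $q(\phi)$ to $\partial+\partial^*+\phi$ through invertible operators, and gives (iii).

If $g$ is a chain equivalence and $\phi'$ is chain homotopic to $g^*\phi g$, then a linear path followed by
\[\begin{pmatrix}\cos\vartheta\cdot\phi&\sin\vartheta\cdot\phi g\\\sin\vartheta\cdot g^*\phi&-\cos\vartheta\cdot g^*\phi g\end{pmatrix},\qquad0\le\vartheta\le\pi,\]
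and another linear path joins $\phi\oplus-\phi'$ to its negative through dualities, as in \cite{HR1}. Subdivision and homotopy equivalences give such data with propagation bounded independently of $k$. This proves (ii).
\end{proof}

We use (iii) in the usual way. Bounded uniformly continuous functions on $\widetilde W$ commute asymptotically with this Roe algebra, so a projection $e$ over them cuts down its $K$-theory classes for large $k$. If $\mathsf D$ is the signature operator and $e$ is smooth with bounded derivative, then $[k^{-1}\mathsf D,e]\to0$. Hence for large $k$ the signature of $ea_ke$ is the index of the twisted operator $e\mathsf De$. We call this the \emph{index formula}. It applies equally in families and to compactly supported differences of projections.

\subsection{Twisting by a Clifford symbol}\label{sec:twist}

Let $I$ be a finite set of odd cardinality at least $3$. For $v\in\R^I$ with $\|v\|_\infty\ge1$ define $t(v),\ell(v)\in\R^I$ by
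\[t(v)_\alpha=\max(-1,\min(1,4v_\alpha)),\qquad\ell(v)_\alpha=\frac{\mathrm{sign}(v_\alpha)(|v_\alpha|-\frac34)_+}{\sum_{\alpha'}(|v_{\alpha'}|-\frac34)_+}.\]
Let $\cc(v)$ be the operator on $\Lambda^*\C^I$ given by exterior multiplication by $t(v)$ plus contraction with $\ell(v)$. If $\|v-v'\|_\infty\le\frac12$ then $\langle\ell(v),t(v')\rangle=1$, and therefore
\begin{equation}\label{eq:clifford}
\cc(v)\cc(v')+\cc(v')\cc(v)=2.
\end{equation}

Let $c_\alpha$ be the sum of exterior multiplication and contraction by the $\alpha$th basis vector, and let $J$ be a hermitian unitary multiple of $\prod_\alpha c_\alpha$. It commutes with the $c_\alpha$ and anticommutes with the corresponding differences. So $J\cc(v)$ is hermitian and invertible. Deforming $\ell$ to $t$, and then both to $v$, joins it to $\sum v_\alpha Jc_\alpha$. The $Jc_\alpha$ are Clifford generators whose product is a scalar. Hence the signature of $J\cc$ is a non-zero multiple of the Bott class of $S^{|I|-1}$.

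For a cubical subcomplex $Z\subset[0,1]^I$ put
\[P=P(Z)=\{b\in[-1,2]^I\mid\|z-b\|_\infty\ge\tfrac13\text{ for all }z\in Z\}.\]
This compact polyhedron is a deformation retract of $\R^I\setminus Z$. Let $\beta\in K^0(Z\times P)$ be the signature of $J\cc(3(z-b))$. Its Chern character is a non-zero multiple of the class which induces Alexander duality between $H^*(Z;\Q)$ and $\widetilde H_*(P;\Q)$.

Let $q$ be a form with index set $\J$. A \emph{chain} is a sequence of indices in which consecutive terms are equal or joined by a non-zero entry of $q$ or $q^{-1}$. Call $q$ \emph{tame} over a map $F\colon\J\to Z$ if there is an $N$ such that, along every chain of length $4N+4$, the values of $F$ are pairwise $\frac16$-close and the union of their supports has at most $N$ elements. For $b\in P$ let $\CC$ be the diagonal matrix with entries $\cc_i=\cc(3(F(i)-b))$, and put
\[q^F=\tfrac12J(q\CC+\CC q),\]
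where $q$ stands for $q\otimes1$. This is a hermitian matrix depending continuously on $b$. The next lemma needs no bounds on norms.

\begin{Lemma}\label{tame}
If $q$ is tame over $F$, then $q^F$ is invertible for every $b\in P$.
\end{Lemma}

\begin{proof}
As $\CC^2=1$ we have $q^F=Jq\CC(1+\frac12\nu)$, where $\nu=\CC q^{-1}[\CC,q]$. An entry of $\nu^{2N+2}$ is a linear combination, over chains $i_0,\dots,i_{4N+4}$, of products
\[\cc_{i_0}(\cc_{i_1}-\cc_{i_2})\,\cc_{i_2}(\cc_{i_3}-\cc_{i_4})\cdots\cc_{i_{4N+2}}(\cc_{i_{4N+3}}-\cc_{i_{4N+4}}).\]
By \eqref{eq:clifford}, each difference anticommutes with every $\cc_i$ of the chain, and hence with every difference. So the product is an alternating multilinear function of its $2N+2$ differences.

Along the chain at most $N$ coordinates of $F$ vary. The differences of the vectors $t$ therefore span at most $N$ dimensions, and the vectors $\ell$ span at most $N+1$. So the $2N+2$ differences are linearly dependent, and $\nu^{2N+2}=0$.
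\end{proof}

\subsection{The transfer}\label{sec:transfer}

We now make forms over $G$ tame. For $x\in G$ let $\T_x\subset\T$ consist of the trails which can be written with $x_0=x$ and $\tau_i\ge i$ for $i\le6n$. Finitely many of the moments $\int_{\gamma=z}t^j\,dt$ embed it as a compact semialgebraic set, so it can be triangulated.

For $\rho\ge d_S(x,y)$ define $\mathrm{sh}^x_\rho\colon\T_y\to\T_x$ by waiting at $x$ for time $\rho$, then following the given trail, and discarding the end. The maps $\mathrm{sh}^x_\rho$ contract $\T_x$. Write $T_{xy}=\mathrm{sh}^x_{d_S(x,y)}$, so that $T_{xx}=1$. If $d_S(x,y),d_S(y,z)\le1$, then $T_{xy}T_{yz}$ is homotopic to $T_{xz}$: first postpone the jump from $x$ to $y$ until no time is spent at $y$, and then shorten the wait at $x$. Throughout this homotopy the new trail agrees, after its initial segment, with the old one shifted by at most $2$.

Triangulate the $\T_x$ equivariantly, and let $C_x$ be their simplicial chain complexes. Approximate the maps $T_{xy}$ for $d_S(x,y)\le2$, and the homotopies above, equivariantly by real chain maps and chain homotopies, keeping $T_{xx}=1$. For a fine enough triangulation, these and the differential only join simplices whose barycentres are $\eta$-neighbours.

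Following \cite{BL}, consider the complex $\End(C_x)=C_x\otimes C_x^*$ with the supertrace pairing $\mathrm{str}(\bar XY)$. Multiply both the pairing and the differential by $\sqrt{-1}$ on odd elements. The pairing then has a hermitian unitary matrix $\Theta$, which interchanges the two simplices of a basis element and satisfies $\Theta\partial+\partial^*\Theta=0$. The chain maps $\widehat T_{xy}(X)=T_{xy}XT_{yx}$ satisfy $(\Theta\widehat T_{xy})^*=\Theta\widehat T_{yx}$ and $\widehat T_{xy}\widehat T_{yz}\simeq\widehat T_{xz}$.

Let $a$ be a form whose index set has a finite-to-one map $i\mapsto x(i)$ to $G$, with propagation at most $1$. On $\bigoplus_i\End(C_{x(i)})$ define $\widetilde a=(a_{ij}\widehat T_{x(i)x(j)})$. The chosen homotopies show that $\widetilde{a^{-1}}$ is a homotopy inverse of $\widetilde a$. So $\Theta\widetilde a$ is a duality, with a contraction given by a universal polynomial in these data. Define
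\[\tr(a)=q(\Theta\widetilde a).\]
This is additive and continuous in $a$, preserves $G$-invariance, and $\tr(-a)$ is homotopic to $-\tr(a)$.

An index of $\tr(a)$ determines an index $i$ of $a$ and two trails $\gamma,\gamma'$, the barycentres of its simplices. A \emph{move} replaces each trail by an $\eta$-neighbour, may interchange the two, and fixes $i$ or changes it along a non-zero entry of $a^{\pm1}$. By construction there is an absolute constant $c_0$ such that a non-zero entry of $\tr(a)^{\pm1}$ spans at most $c_0$ moves.

Return to $\widetilde W$, and place the indices of the $a_k$ in $G$ using a bounded fundamental domain. Choose $S$ so large that the forms and homotopies of Lemma \ref{fine} have propagation at most $1$. Choose an equivariant Lipschitz map $f^0\colon\widetilde W\to[0,1]^G$ with $\max_zf^0_z=1$ and each $f^0_z$ compactly supported. Let $N_0$ bound the number of $f^0_z$ which are non-zero on a unit ball. Apply Proposition \ref{cover} with $\delta$ so small and $n$ so large that
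\[N=\lceil2\delta n\rceil+N_0\qquad\text{satisfies}\qquad c_0(4N+4)\le n/20.\]
For $\omega\in\Omega$ and $s\in[0,1]$ define, coordinatewise,
\[F_s(i,\gamma,\gamma')=\max\big\{\min(1,2-2s)f^0(i),\ \min(1,2s)f(\omega,\gamma),\ \min(1,2s)f(\omega,\gamma')\big\}.\]
Note that $F_1$ makes sense for every $a$, and that $F_0=f^0$ ignores the trails. For some $R'$ all these vectors lie in
\[X=\{v\in[0,1]^G\mid\max v=1,\ \mathrm{diam}(\mathrm{supp}\,v)\le R'\},\]
a cubical complex on which $G$ acts properly and cocompactly. A family of disjoint subsets $G_\alpha\subset G$, $\alpha\in I$, defines a map $X\to[0,1]^I$ by $v\mapsto(\max_{z\in G_\alpha}v_z)_\alpha$. We continue to write $F_s$ for the composite with any such map.

\begin{Lemma}\label{transfer}\mbox{}
\begin{enumerate}[(i)]
\item If $a$ has propagation at most $1$, then $\tr(a)$ is tame over $F_1$.
\item For large $k$ the form $\tr(a_k)$ is tame over every $F_s$. Over $F_0$ it is, up to tame homotopy and congruence by a matrix commuting with $\CC$, the sum of $a_k$ and a form tamely homotopic to its negative.
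\end{enumerate}
\end{Lemma}

\begin{proof}
A chain of length $4N+4$ consists of at most $n/20$ moves. So the assertions about tameness follow from Proposition \ref{cover}(ii) and Lemma \ref{fine}(i).

Over $F_0$ we need not control the trails. Let $\epsilon_x\colon C_x\to\C$ be the augmentation and $\iota_x\colon\C\to C_x$ an equivariantly chosen vertex. Deform $T_{xy}$ linearly to the chain homotopic map $\iota_x\epsilon_y$. This is a path of dualities. At its end the splitting
\[\End(C_x)=\C\,\iota_x\epsilon_x\oplus\{Y\mid\epsilon_xY\iota_x=0\}\]
exhibits the duality as the sum of $a_k$ and the zero duality on a contractible complex. The latter is its own negative. The change of basis fixes $i$, so it commutes with $\CC$.
\end{proof}

\subsection{Higher signatures}

\begin{Thm}\label{novikov}
For every group $G$ and $u\in H^*(\B G;\Q)$, the number $\langle L(W)u,[W]\rangle$ is an oriented homotopy invariant of closed smooth manifolds over $\B G$.
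\end{Thm}

\begin{proof}
We may assume that $G$ is finitely generated and, multiplying by a circle, that the dimension is even. Let $W=W_0\sqcup-W_1$ be as in Lemma \ref{fine}(ii). We show that its higher signatures vanish.

For a large finite set of labels, the local lemma gives an invariant probability measure on the compact space of labellings of $G$ which are injective on balls of radius $R'$. Replace $\Omega$ by its product with this space. Colour $z\in G$ by the pattern of labels of the elements $zg$ with $d_S(1,g)\le R'$, and let $I$ be the set of colours, enlarged if necessary to have odd cardinality. The colour classes define an invariant map $\Omega\times X\to[0,1]^I$, whose image $Z$ is a cubical subcomplex. The colours of two elements at distance at most $R'$ determine their relative position. Hence the projection $\Omega\times X\to X/G$ factors through $Z$.

Put $\mathcal A=C(\Omega)\rtimes_rG$. By Lemmas \ref{tame} and \ref{transfer}, for large $k$ the matrices $\tr(a_k)^{F_s}$ are invertible over $\mathcal A\otimes C(P)$. Their signature in $K_0(\mathcal A\otimes C(P))\otimes\Q$ is independent of $s$. For $s=1$ it vanishes, because $a_k$ is homotopic to $-a_k$ with propagation at most $1$. For $s=0$ it is the signature of $a_k^{F_0}$.

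By Lemma \ref{fine}(i), functions on $Z$, acting through $F_0$, commute asymptotically with $a_k^{\pm1}$. Cutting down by the two spectral projections of $a_k$ and subtracting assigns to each $e\in K^*(Z)$ classes $\mathrm{ind}_k(e)\in K_*(\mathcal A)$ for large $k$. The signature of $a_k^{F_0}$ is the result of applying this to $\beta$. By Alexander duality we have $\beta=\sum e_\nu\times e'_\nu$ rationally, where the $e_\nu$ form a basis of $K^*(Z)\otimes\Q$ and the $e_\nu'\in K^*(P)\otimes\Q$ are linearly independent. So $\sum\mathrm{ind}_k(e_\nu)\times e'_\nu=0$, and the K\"unneth theorem shows that $\mathrm{ind}_k(e)$ is torsion for every $e$.

Let $e$ be pulled back from a vector bundle on $X/G$. By the index formula, $\mathrm{ind}_k(e)$ is the image of the index in $K_0(C^*_rG)$ of the signature operator twisted by $(f^0)^*e$. The invariant measure extends the canonical trace to $\mathcal A$, so Atiyah's $L^2$-index theorem \cite{At} gives
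\[\sum_j2^j\big\langle L(W)\,(f^0)^*\mathrm{ch}_j(e),[W]\big\rangle=0.\]
Chern characters span $H^{\mathrm{ev}}(X/G;\Q)$. Since the action is proper, $H^*(X/G;\Q)=H^*_G(X;\Q)$, and every class pulled back to $W$ from $\B G$ comes from this group.
\end{proof}

\begin{Cor}\label{bound}
If a closed, oriented, smooth manifold over $\B G$ bounds a finite oriented Poincar\'e pair over $\B G$, then its higher signatures vanish.
\end{Cor}

\begin{proof}
We may take $G$ finitely presented. Theorem \ref{novikov} is then equivalent to rational injectivity of the $L$-theoretic assembly map \cite[\S24]{Ra}. The class $L(W)\frown[W]$ assembles to the symmetric signature, which vanishes on Poincar\'e boundaries.
\end{proof}

\subsection{A local signature}\label{sec:local}

We also need a version without equivariance. Let $G$ be infinite and fix one $\omega\in\Omega$. For finite $I\subset G$ let $Z_I$ be the projection of $X\cup\{0\}$ to $[0,1]^I$. The one-point compactification of $X$ is the inverse limit of the $Z_I$, so $H^*_c(X;\Q)=\mathrm{colim}_I\widetilde H^*(Z_I;\Q)$.

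Let $a$ be a family of forms of propagation at most $1$, parametrised by a compact space $T$. Put $q=\tr(a)$, and let $F$ be the projection of $F_1$ to $Z_I$. Let $q^0$ be the twist of $q$ by the constant map $0$. Then $K=q^F-q^0$ is supported on $\J_0\times\J_0$ for a finite set $\J_0$. Consider the finite hermitian matrix
\begin{equation}\label{eq:schur}
\begin{pmatrix}K&1\\1&-(q^0)^{-1}|_{\J_0}\end{pmatrix}.
\end{equation}
It is invertible, because on $\J_0$ the matrix $1+(q^0)^{-1}K$ has the inverse $1-(q^F)^{-1}K$. Enlarging $\J_0$ adds a metabolic summand, so its signature in $K^0(P\times T)$ is well defined. When all the operators are bounded, taking a Schur complement shows that it is the relative signature of $q^F$ and $q^0$. Pairing its Chern character with the Alexander dual of $u\in\widetilde H^*(Z_I;\Q)$ gives a class in \v Cech cohomology
\[j(a,u)\in H^*(T;\Q).\]
It is linear in $u$, additive and homotopy invariant in $a$, and $j(-a,u)=-j(a,u)$.

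Say that $a$ is \emph{invertible over} $B\subset G$ if it comes with a matrix of propagation at most $1$ which is inverse to it in the rows and columns lying over $B$. The matrix \eqref{eq:schur}, and the algebraic identities showing it to be invertible, only involve entries within a fixed distance of $I$. So $j(a,u)$ is defined as soon as $a$ is invertible over a large finite set. In fact much less is needed to compute it.

\begin{Lemma}\label{local}
For $u\in\widetilde H^*(Z_{I_0};\Q)$ there is a finite set $B\subset G$ with the following property. For all $g\in G$ and $I\supset gI_0$, the class $j(a,gu)$ depends only on the restriction of $a$ to $gB$, up to homotopy through families invertible over $gB$.
\end{Lemma}

\begin{proof}
The class $gu$ extends to $Z'=Z_{gI_0}\times[0,1]^{I\setminus gI_0}\supset Z_I$, so its Alexander dual is carried by $P(Z')$. Inside $Z'$ we may scale the coordinates of $F$ outside $gI_0$ down to zero, and this preserves tameness. Afterwards $F$ vanishes beyond a fixed distance from $gI_0$. The matrix \eqref{eq:schur} and the proof of its invertibility then involve only entries within a distance of $gI_0$ which is bounded in terms of $R$, $n$ and $N$. This bound does not depend on $g$ or $I$.
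\end{proof}

\section{Abelian normal subgroups of aspherical manifolds}\label{sec:normal}

In this section $W$ is a closed, connected, oriented, smooth, aspherical $w$-manifold with fundamental group $\pi$, and $A$ is an abelian normal subgroup. It is torsion-free of rank $r\le w$. Put $Q=\pi/A$, and let $W_A$ be the cover of $W$ with fundamental group $A$.

\subsection{The dimension of the quotient}

\begin{Prop}\label{cd}
If $A\cong\Z^r$, then $\mathrm{cd}_\Q(Q)<\infty$ and $H^j(Q;\Q)=0$ for $j>w-r$.
\end{Prop}

\begin{proof}
We first construct a free resolution of $\R$ over $\R Q$ all of whose differentials are supported in one finite subset of $Q$. The construction is a variant of that of Shamash and Eisenbud for complete intersections.

Put $V=A\otimes\R$. The simplicial abelian group $E_\bullet A/A$ acts freely on $Y=A\backslash E_\bullet\pi$ with quotient $E_\bullet Q$, compatibly with the actions of $Q$. Its algebra $\mathcal R$ of normalised real chains has the equivariant multiplicative quasi-isomorphism
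\[\mathcal R\longrightarrow\Lambda^*V,\qquad[a_1|\cdots|a_j]\longmapsto a_1\wedge\dots\wedge a_j/j!.\]
The bar construction $C'=B(\Lambda^*V,\mathcal R,C_*(Y))$ is a complex of free $\R Q$-modules with a compatible action of $\Lambda^*V$. It is equivalent to the finite free complex $C=C_*(W_A;\R)$, and
\[\R\otimes^{\mathbb L}_{\Lambda^*V}C'\simeq C_*(E_\bullet Q)\simeq\R.\]
Hence the Koszul complex $C'\otimes\Sym^*(V[2])$ is a free resolution of $\R$. Its differential is that of $C'$ perturbed by $\tau=\sum_iv_i\otimes\partial/\partial v_i$, for a basis $(v_i)$ of $V$.

Add to $C'$ a contractible free complex on which $V$ acts trivially, so that it deformation retracts equivariantly onto $C$, with inclusion $\iota$, projection $\rho$ and homotopy $h$. The homological perturbation lemma gives a free resolution $\mathcal P=C\otimes\Sym^*(V[2])$ with differential $\partial_C+\sum_{j\ge0}\rho\tau(h\tau)^j\iota$. The $j$th term raises the degree in $C$ by $2j+1$, so only finitely many terms are non-zero. Each is a finite sum of tensor products of a linear endomorphism of $C$ with one of $\Sym^*V$. Since $C$ has a finite basis over $\R Q$, the differential of $\mathcal P$ is supported in a finite set, which we enlarge to a generating set $S$ of $Q$.

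Define a comparison map $\varphi\colon\mathcal P\to C_*(E_\bullet Q)$ on basis elements by letting $\varphi(b)$ be the cone on $\varphi(\partial b)$ with apex $1$. By induction it only involves simplices whose consecutive vertices have distance at most $1$. In degrees up to $6n$ it therefore lands in $C_*(\T)$.

Apply Proposition \ref{cover} with $\delta=1$, and put $\Phi=f/\sum_zf_z$. Integration of Whitney forms,
\[\sigma\longmapsto\sum_{z_0,\dots,z_j}\Big(\int_\Omega\int_\sigma\Phi_{z_0}\,d\Phi_{z_1}\wedge\dots\wedge d\Phi_{z_j}\Big)\,z_0\wedge\dots\wedge z_j,\]
is by Stokes' theorem an equivariant, augmentation preserving chain map from $C_*(\T)$ to the projective resolution $\Lambda^{*+1}(\R Q)$. At most $n$ coordinates of $\Phi$ are non-zero at any point, so this map vanishes in degree $n$. Its composite with $\varphi$ extends to an equivalence of projective resolutions which is zero in degree $n$. So $\mathrm{cd}_\Q(Q)=\mathrm{cd}_\R(Q)<n$.

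Finally, let $m$ be the rational homological dimension of $Q$, and choose a $\Q Q$-module $U$ with $H_m(Q;U\otimes H_r(A;\Q))\ne0$. This group is the corner of the Lyndon--Hochschild--Serre spectral sequence, so it equals $H_{m+r}(\pi;U)$. Hence $m+r\le w$.
\end{proof}

\subsection{Finite generation}

\begin{Thm}\label{fg}
The group $A$ is finitely generated.
\end{Thm}

\begin{proof}
By a \emph{lattice} we mean a subgroup of $A$ isomorphic to $\Z^r$. It suffices to find a lattice $A_1$ which is normal in $\pi$. Indeed, $\pi/A_1$ is then of type $\mathrm{FP}_\infty$, and has finite rational cohomological dimension by Proposition \ref{cd}. By a theorem of Kropholler \cite[\S5]{Kr}, such a group has a bound on the orders of its finite subgroups. So the locally finite group $A/A_1$ is finite.

We may assume that $Q$ is infinite and, multiplying by a circle, that $w$ is even. Let $T$ be the compact group of characters of $A$, so that $H^*(T;\Q)=\Lambda^*(A\otimes\Q)$. Matrices over $\C\pi$ are $T$-families of matrices with indices over $Q$. We regard the forms $a_k$, and the complex $(E,\partial,\phi)$ underlying $a_1$, in this way, and apply Section \ref{sec:local} with $G=Q$.

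\emph{Step 1: local contractions.} Fix a lattice $A_0$. Since $W_A\simeq\B A$, the inclusion of any finite subcomplex is homotopic, inside a larger finite subcomplex, to a map factoring through the torus of some lattice containing $A_0$. If $\chi\in T$ is non-trivial on $A_0$, the $\chi$-twisted chain complex of that torus has a contraction depending continuously on $\chi$. Use the translates of this fact by $Q$ to build a contraction of the twisted chains of $W_A$, by induction over the $w+1$ skeleta. We obtain a constant $\rho$ with the following property. For finite $B\subset Q$ let
\[A(B)=\bigcap\{gA_0\mid g\text{ within distance }\rho\text{ of }B\},\]
which is a lattice. Then $E$ has a contraction over $B$ of propagation at most $\rho$, defined and continuous for $\chi$ outside the annihilator $A(B)^\perp$.

Let $t\colon T\to\R$ be continuous and nowhere zero on $A(B)^\perp$. Then $t\phi$ is a duality over $B$. Indeed, where $t\ne0$ we rescale the contraction belonging to $\phi$, off $A(B)^\perp$ we use the contraction of $E$, and we combine the two by a partition of unity on $T$. After a fixed increase of $\rho$ we get a family $q(t\phi)$ which is invertible over $B$, unique up to homotopy, and of propagation bounded independently of $B$ and $t$.

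Choose $S$ so that this propagation, too, is at most $1$. Then choose $n$ and $X$ as in Section \ref{sec:transfer}. We abbreviate $j(q(t\phi),u)$ to $j(t,u)$.

\emph{Step 2: a non-zero signature.} By Poincar\'e duality $H^i(\pi;\Q Q)=H^i_c(W_A;\Q)=H_{w-i}(A;\Q)$. This vanishes for $i<w-r$ and is a line for $i=w-r$. Each row of the Lyndon--Hochschild--Serre spectral sequence is a finite sum of copies of $H^*(Q;\Q Q)$. Considering the lowest non-zero degree shows that inflation
\[H^{w-r}(Q;\Q Q)\longrightarrow H_c^{w-r}(W_A;\Q)\]
is an isomorphism. Let $u\in H_c^{w-r}(X;\Q)$ be the image of a generator. Every translate $gu$ is a non-zero multiple of $u$.

We claim that $j(1,u)\ne0$, for any $I$ over which $u$ is defined. By Lemma \ref{fine}(ii) it equals $j(a_k,u)$. By Lemma \ref{transfer}(ii), for large $k$ it can be computed from the relative signature of $a_k^{F_0}$ and $a_k^0$. The index formula identifies this with the index of the family of signature operators on $W_A$, twisted by the flat line bundles $\chi$ and by the compactly supported pull-back of $\beta-\beta|_{\{0\}\times P}$. Let $\mathcal L\to W_A\times T$ be the universal flat line bundle. By the families index theorem, as in \cite{Lu}, the component of $j(1,u)$ in $H^r(T;\Q)$ is a non-zero multiple of
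\[\int_{W_A}(f^0)^*u\cdot c_1(\mathcal L)^r.\]
This is non-zero, since $(f^0)^*u$ is Poincar\'e dual to a generator of $H_r(A;\Q)$.

\emph{Step 3: an invariant lattice.} Choose $B$ for $u$ as in Lemma \ref{local}, and put $A_-=A(B)$. Choose a lattice $A_+$ such that the entries of $\partial$ and $\phi$ over the $\rho$-neighbourhood of $B$ lie in $\C A_+$. We show that $gA_-\subset A_+$ for all $g\in Q$. The normal closure of $A_-$ is then the required lattice.

Otherwise there are $g\in Q$ and $\xi\in A_+^\perp$ with $\xi\notin(gA_-)^\perp$. Take $I$ so large that $u$ and $gu$ are proportional in $\widetilde H^*(Z_I;\Q)$. Take a finite set $B'\supset B\cup gB$ so large that $j$ is defined for families invertible over $B'$. The closed subgroup $(A(B')\cap A_+)^\perp$ contains $\xi$, and contains $(gA_-)^\perp$ as an open subgroup. Choose a continuous $t\colon T\to\R$ which is $1$ on $(gA_-)^\perp$ and $-1$ on the rest of $(A(B')\cap A_+)^\perp$. Put $t'(\chi)=t(\xi\chi)$. Both $j(t,-)$ and $j(t',-)$ are defined.

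On $A(gB)^\perp=(gA_-)^\perp$ we have $t=1$ and $t'=-1$. Linear interpolation of functions and Lemma \ref{local} give $j(t,gu)=j(1,gu)=-j(t',gu)$. As $gu$ is a non-zero multiple of $u$,
\[j(t,u)=j(1,u)=-j(t',u).\]
On the other hand, translation by $\xi$ does not change $\partial$ and $\phi$ near $B$. By Lemma \ref{local}, $j(t',u)$ is therefore the translate of $j(t,u)$ by $\xi$. Translations act trivially on $H^*(T;\Q)$, so $j(t',u)=j(t,u)$. Hence $j(1,u)=0$, contradicting Step 2.
\end{proof}

\section{Vanishing of tautological classes}\label{sec:vanishing}

From now on cohomology has rational coefficients unless others are indicated.

\subsection{Fibre homotopy invariance}

The following replaces the use of the block Borel conjecture in \cite{HLLRW}.

\begin{Prop}\label{invariance}
Let $N$ be a closed, oriented, smooth, aspherical manifold with fundamental group $\Lambda$, and let a group $G$ act on $\Lambda$ by orientation preserving automorphisms. Let $E\to B$ be a smooth $N$-bundle with a section $s$, whose monodromy on $\Lambda$ is induced by a map $\rho\colon B\to\B G$. Then the rational Euler and Pontryagin classes of $s^*T_v$ lie in the image of $\rho^*$.
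\end{Prop}

\begin{proof}
As a fibration with section, $E\to B$ is pulled back from $\B(\Lambda\rtimes G)\to\B G$. Regard $\Z\Lambda$ as the permutation module on $(\Lambda\rtimes G)/G$. As $H^*(\Lambda;\Z\Lambda)$ is $\Z$, concentrated in degree $\dim N$, a unique class in $H^{\dim N}(\Lambda\rtimes G;\Z\Lambda)$ restricts to the orientation class. Let $U\in H^{\dim N}(\Lambda\rtimes G;\Z)$ be its augmentation. By the same uniqueness over $B$, the pull-back of $U$ to $E$ is the image of the Thom class of the section. Restricting to the section proves the claim for the Euler class.

For the Pontryagin classes we must show that $\langle s^*L(T_v),z\rangle=0$ whenever $z\in H_*(B;\Q)$ and $\rho_*z=0$. A non-zero multiple of $z$ is represented by a closed stably framed manifold $B'\to B$ which bounds a compact oriented manifold $Y$ over $\B G$. Let $E'\to B'$ be the pulled back smooth bundle. As a fibration it extends over $Y$, so $E'$ bounds a finite Poincar\'e pair over $\B(\Lambda\rtimes G)$; compare \cite{Go2}. By Corollary \ref{bound},
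\[0=\langle L(E')U,[E']\rangle=\langle s^*L(T_v),[B']\rangle.\qedhere\]
\end{proof}

\subsection{Pontryagin classes}

The next argument is in the spirit of Quillen's comparison of the stable homology of affine and general linear groups. With Section \ref{sec:normal} it proves the second theorem of the introduction.

\begin{Thm}\label{pontryagin}
In the notation of Section \ref{sec:normal}, the rational Pontryagin classes of $W$ lie in the image of $H^*(Q)\to H^*(\pi)$.
\end{Thm}

\begin{proof}
By Theorem \ref{fg} we have $A\cong\Z^r$. Choose an even $m\ge w$, and let $N\to W$ be the linear torus bundle associated with the $\pi$-module $A^m$. Then $N$ is closed, orientable and aspherical, with fundamental group $\Lambda=A^m\rtimes\pi$. Let $s\in\Z^m$ act on $\Lambda$ by
\[(a_1,\dots,a_m;g)\longmapsto\Big(a_1,\dots,a_m;\big(2\textstyle\sum_is_ia_i\big)g\Big),\]
where the sum is taken in $A\subset\pi$. These are squares of automorphisms, so they preserve the orientation. Put $G=\Lambda\rtimes\Z^m$, acting on $\Lambda$ by conjugation.

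Proposition \ref{invariance}, applied to $N\times N\to N$ with the diagonal section, shows that the Pontryagin classes of $N$ extend to $G$. The zero section $W\subset N$ has flat normal bundle. Hence the Pontryagin classes of $W$ lie in the image of $H^*(G)\to H^*(\pi)$. We show that in degrees at most $2m$ this image comes from $Q$.

Put $V=A\otimes\Q$, and let $\pi_\Q$ be the push-out of the extension $\pi$ along $A\to V$. The same formula defines $G_\Q=(V^m\rtimes\pi_\Q)\rtimes\Q^m$. The kernel of $G\to Q$ is nilpotent, and its rationalisation is the kernel $H$ of $G_\Q\to Q$. Therefore $H^*(G_\Q)\cong H^*(G)$. By Nomizu's theorem \cite{No}, $H^*(H)$ is the cohomology of an exterior algebra with generators $\theta_\xi$, $\alpha_{i,\xi}$ and $\tau_i$, linear in $\xi\in V^*$. After rescaling, the only non-zero differential on generators is
\[d\theta_\xi=\sum_{i=1}^m\alpha_{i,\xi}\tau_i.\]

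Let $K$ be the group of automorphisms of $G_\Q$ generated by permutations of the indices and the scalings $(a_i,s_i)\mapsto(2a_i,s_i/2)$. It fixes $\pi_\Q$ pointwise, and acts semisimply on this exterior algebra. A monomial fixed by the scalings involves, for each $i$, either no generator with index $i$ or a single product $\alpha_{i,\xi}\tau_i$. The $K$-invariant subcomplex is thus the truncated Koszul complex
\[\Lambda^*V^*\otimes\big(\Sym^*V^*/\Sym^{>m}V^*\big),\]
which has no cohomology in degrees $1,\dots,2m$. So the semisimple modules $H^b(H)$, $1\le b\le2m$, have no trivial summand. Hence some $\varepsilon\in\Q[K]$ of augmentation $1$ annihilates them all.

Let $x\in H^j(G_\Q)$ with $j\le2m$. In the Lyndon--Hochschild--Serre spectral sequence of $G_\Q\to Q$, the element $\varepsilon$ annihilates the rows $1,\dots,2m$. Therefore $\varepsilon^jx$ is pulled back from $Q$. As $K$ fixes $\pi$, the classes $x$ and $\varepsilon^jx$ have the same restriction to $\pi$.
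\end{proof}

\subsection{The Euler class and the main theorem}

\begin{Lemma}\label{euler}
Let $E\to B$ be an oriented smooth $M$-bundle, with $M$ and $B$ closed aspherical manifolds. If $\Gamma=\pi_1(M)$ contains a subgroup $A\cong\Z^r$, $r>0$, which is normal in $\pi=\pi_1(E)$, then the rational Euler class of $T_v$ vanishes.
\end{Lemma}

\begin{proof}
The inclusion $A\rtimes\pi\subset\Gamma\rtimes\pi$ is realised by a map from the linear torus bundle over $E$ associated with $A$ to $E\times_BE$, taking the zero section to the diagonal. Pass to the covers with fundamental group $\pi$. We get a map $\xi\to\widehat E$ from the flat vector bundle $\xi$ with fibre $A\otimes\R$. It is proper, because the torus bundle is compact and the map is injective on fundamental groups.

The Thom class of the diagonal gives a compactly supported class on $\widehat E$ which restricts to $e(T_v)$ on $E$. Pulling it back to $\xi$ and using the Thom isomorphism shows that $e(T_v)$ is a multiple of $e(\xi)$, after passing to a double cover if necessary to orient $\xi$. The rational Euler class of a flat $\mathrm{SL}_r(\Z)$-bundle vanishes by Sullivan's theorem \cite{Su}.
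\end{proof}

\begin{proof}[Proof of the main theorem]
(i) The maximal elementary amenable normal subgroup of $\Gamma$ is torsion-free of finite Hirsch length, so it is virtually solvable \cite{HL}. The last non-trivial term $A$ of the derived series of its solvable radical is characteristic in $\Gamma$. By Theorem \ref{fg}, $A\cong\Z^r$ with $r>0$.

Every homology class of a connected space has a non-zero multiple represented by a closed, oriented, smooth, aspherical manifold \cite{Ga}. So it suffices to show that $\langle c(T_v),[E]\rangle=0$ for each oriented smooth $M$-bundle $p\colon E\to B$ over such a manifold. Here $E$ is aspherical and $A$ is normal in $\pi=\pi_1(E)$. By Lemma \ref{euler} we may take $c$ to be a polynomial in Pontryagin classes.

The Pontryagin classes of $TE$ come from $Q=\pi/A$ by Theorem \ref{pontryagin}. So do those of $p^*TB$, as $\pi_1(B)$ is a quotient of $Q$. Hence $c(T_v)$ comes from $Q$. But $H^{\dim E}(Q)=0$ by Proposition \ref{cd}.

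(ii) By (i) we may assume that $\Gamma$ has trivial centre. The universal bundle $E\to B=\B\Diff^+(M)$ is then pulled back, as an oriented fibration, from $\B\Aut^+(\Gamma)\to\B\Out^+(\Gamma)$. Proposition \ref{invariance}, applied to $E\times_BE\to E$ with the diagonal section, shows that $c(T_v)$ is pulled back from $\B\Aut^+(\Gamma)$. Naturality of the Gysin map finishes the proof.
\end{proof}

\section{Examples and questions}\label{sec:questions}

\subsection{Examples}

Part (i) of the main theorem covers every oriented smooth manifold that fibres over a closed aspherical manifold with fibre an infra-solvmanifold of positive dimension, and every oriented manifold finitely covered by such a total space. Many of these have centreless fundamental group. Examples are torus bundles whose monodromy fixes no non-zero vector, over a base with centreless fundamental group. In degree zero the theorem gives the following.

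\begin{Cor}
If the fundamental group of a closed, oriented, smooth, aspherical manifold $M$ has a non-trivial elementary amenable normal subgroup, then all Pontryagin numbers of $M$ vanish. Consequently $M\sqcup M$ is an oriented boundary.
\end{Cor}

The examples of \cite{Bu} show that $M$ itself need not bound.

\subsection{Open questions}

We have treated smooth bundles only, and have not addressed the topological block bundles of \cite{HLLRW}. Within the smooth category two questions remain.

\begin{Question}
Does part (i) of the main theorem hold for every non-trivial amenable normal subgroup?
\end{Question}

For the Euler characteristic this is a theorem of Cheeger and Gromov \cite{CG}. Our argument needs a torus, and does not decide it.

\begin{Question}
Is there an aspherical manifold of odd dimension with a non-zero rational tautological class?
\end{Question}

This is the other half of \cite[Question 5]{HLLRW}. By the main theorem the fundamental group of such a manifold has no non-trivial elementary amenable normal subgroup, and the class comes from its outer automorphism group.

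\end{document}
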